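# On the conformal removability of infinitely renormalizable Julia sets

Claude

*Autonomous unpublished manuscript*

### Maps of bounded type

## §0 Introduction

A compact set $E\subset\mathbb C$ is *conformally removable* if every homeomorphism of the sphere which is conformal off $E$ is a Möbius transformation. A set of positive area is never removable.

A quadratic polynomial $f(z)=z^2+c$ is *renormalizable* if an iterate $f^p$, $p>1$, has a quadratic-like restriction around $0$ with connected filled Julia set $K$. The renormalization is *primitive* if the sets $f^i(K)$, $0\le i<p$, are disjoint. An infinitely renormalizable polynomial is of *bounded type* if only finitely many combinatorial types occur among its successive renormalizations. If it also has complex a priori bounds, we call its Julia set a *Feigenbaum Julia set*.

Kahn [K1] proved that a connected quadratic Julia set is removable when all cycles are repelling and the map is not infinitely renormalizable. He conjectured that every quadratic Julia set is removable. The examples of positive area in [BC] and [AL4] refute this, and those in [AL4] are Feigenbaum Julia sets. Younsi's survey [Y] records the problem of whether area is the only obstruction. We study it for the simplest maps left out of Kahn's theorem.

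**Question 1.** *Is every Feigenbaum Julia set of zero area conformally removable?*

The answer is no.

**Theorem 1.** *There are two primitive combinatorial types $A$ and $B$ with the following property. For a dense set of sequences $\omega\in\{A,B\}^{\mathbb N}$, the Julia set of the quadratic polynomial with combinatorics $\omega$ has zero area and is not conformally removable.*

These Julia sets are dendrites [J2], all cycles are repelling, and the Mandelbrot set is locally connected at the parameters [K2].

The distortion estimates in the proof resemble those of Jiang [J1]. He cut the interval into rings between successive renormalization intervals and applied the $n$-th return map on the $n$-th ring. Koebe space then bounds the distortion of all inverse branches, whatever their length, so an estimate made on a ring holds at every scale. We have similar rings and bounds in the plane. There an orbit can move to shallower rings as well as to deeper ones, and the combinatorics decides which it prefers.

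We start with a Julia set of positive area, carrying a constant electrical conductivity. By changing the combinatorics very deep down, we remove a fraction $d_j$ of its area in microscopic holes. We compensate by lowering the conductivity of what remains by a factor at most $e^{s_j}$, so that the associated quasiconformal map hardly moves. The holes are isotropic, because there is no invariant line field. As a result the relative error in each step is of order $s_j^2$ instead of $s_j$. We can arrange that $\sum d_j=\infty$ while $\sum s_j^2<\infty$.

Our sequences are not periodic. The proof says nothing about stationary combinatorics. In particular it does not decide the period-doubling case, where the area is zero by [DS].

Removability is known for subhyperbolic, Collet–Eckmann and geometrically finite polynomials with connected Julia sets [Jo], [GS], [LMMN]. Conformal removability is now known to be equivalent to removability for continuous $W^{1,2}$ functions (see [N]); we do not use this. The view of the levels as a random walk is due to Avila and Lyubich [AL2], [AL4], and Lemma 4 is a version of their estimate. The control of area under successive perturbations follows the pattern of Buff and Chéritat [BC]. For earlier constructions of exceptional homeomorphisms by successive approximation, see [B].

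## §1 The proof of Theorem 1

The proof takes seven lemmas. We first list the known results that we use.

By [AL4] and [AL1] there are primitive types $A$ and $B$ such that the Julia set with combinatorics $A^\infty$ has positive area and the one with combinatorics $B^\infty$ has zero area. Fix them, put $\Sigma=\{A,B\}^{\mathbb N}$, and let $T$ be the shift. Below, $|E|$ is area. The letters $C$, $c$ and the symbol $\asymp$ refer to positive constants depending only on $A$ and $B$.

**(P1) A priori bounds** ([K2], with the rigidity theorem of [L]). Each $\omega\in\Sigma$ is realized by exactly one polynomial $f=z^2+c(\omega)$, which depends continuously on $\omega$. Write $J=J(\omega)$ for its Julia set. Let $g_n=f^{p_n}:U_n\to V_n$ be its $n$-th renormalization, not rescaled, with Julia set $K_n\ni0$. Thus $K_0=J$. Put
$$r_n=\operatorname{diam}K_n,\qquad \mathcal A_n=V_n\setminus U_n .$$
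Then $r_{n+1}\asymp r_n\to0$, and smooth domains can be chosen so that:

- $V_{n+1}\subset U_n$, $V_n\subset B(0,Cr_n)$, and the maps $g_n$ rescaled by $r_n$ lie in a compact family;
- the sets $K_n$, $\partial U_n$, $\partial V_n$ are at mutual distance at least $cr_n$;
- $g_n$ extends to a quadratic-like map whose range contains the $cr_n$-neighborhood of $V_n$ and misses $f^i(K_n)$ for $0<i<p_n$.

**(P2) Convergence of renormalization** ([M2], [AL3]). Suppose $T^n\omega=T^{n'}\omega'$. For each $k\ge0$, the maps $g_{n+k}$ and $g'_{n'+k}$ are conjugate on a $cr_{n+k}$-neighborhood of $K_{n+k}$ by a quasiconformal map of the plane with dilatation at most $1+Ce^{-ck}$. (The rescaled maps are exponentially close. One pulls back a nearly conformal identification of their fundamental annuli.) In particular, $g_n$ is $C$-quasiconformally conjugate to the polynomial with combinatorics $T^n\omega$.

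**(P3)** ([M1]). The orbit of almost every point of $J$ converges to the postcritical set. The map $g_n$ has no invariant line field on $K_n$.

**(P4) Area distortion** ([A]). If $\psi$ is an $M$-quasiconformal map of the plane, $M\le C$, and $E$ is contained in a disk $D$, then $|\psi E|/|\psi D|\le C(|E|/|D|)^{1/M}$.

The sets $K_n$ have no interior. They vary continuously with $\omega$ in the Hausdorff metric, so $|K_n|$ is upper semicontinuous in $\omega$. Put
$$x_n=|K_n|/r_n^2,\qquad \beta_n=|\mathcal A_n\setminus J|/r_n^2>0 .$$

The connected set $K_{n-1}$ crosses $\mathcal A_n$. Hence $\mathcal A_n$ contains a disk of radius $cr_n$ centered on $K_{n-1}$. By compactness there is a uniform $L$ such that $g_{n-1}^L$ maps part of this disk onto $V_{n-1}$, with bounded derivative. Therefore
$$|\mathcal A_n\cap g_{n-1}^{-L}(E)|\ge c|E|\qquad\text{for measurable } E\subset V_{n-1}. \tag{1}$$
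Taking $E=\mathcal A_{n-1}\setminus J$ gives
$$\beta_n\ge c\,\beta_{n-1}. \tag{2}$$

**Lemma 1.** *Almost every point of $J$ lands in every $K_n$. If $|J|>0$, then $0$ is a density point of $J$, so $\beta_n\to0$, and each $g_n$ is ergodic on $K_n$.*

*Proof.* An orbit which converges to the postcritical set eventually stays in $U_n$ under iteration of $g_n$. So it lands in $K_n$.

Let $E\subset J$ be completely invariant with $|E|>0$. Choose a density point $z$ of $E$ which lands in every $K_n$ and is not a preimage of $0$. Let $k$ be the first time that $f^k(z)\in K_n$.

The pullback of $V_n$ along this orbit is univalent. Indeed, $V_n$ meets the postcritical set only in $K_n$. So a pullback containing $0$ is one of the domains $g_n^{-i}(V_n)$, and the orbit would have entered $K_n$ earlier.

By the Koebe theorem the corresponding pullbacks of $U_n$ are neighborhoods of $z$ of bounded shape. They shrink to $z$ because $z\in J$. Hence the density of $E$ in $U_n$ tends to one, and $0$ is a density point of $E$. Two disjoint sets cannot share a density point, so $f$ is ergodic. The statement for $g_n$ follows from (P2). ∎

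Say that $\omega$ is *eventually $A$* if $T^n\omega=A^\infty$ for some $n$. By (P2), (P4) and Lemma 1, such a sequence has $|J|>0$, and $x_n\asymp1$ whenever $T^n\omega=A^\infty$. In the same way, $|J|=0$ if $\omega$ is eventually $B$.

Let $Q_0$ be the unit square centered at $0$. For a square $Q$, let $tQ$ be the concentric square $t$ times as large, and let $\alpha_Q$ be the similarity, without rotation, from $Q_0$ onto $Q$. Let $\mathcal U(r)$ be the compact family of univalent maps
$$\varphi:\operatorname{int}3Q_0\to B(0,C_1r),\qquad |\varphi'(0)|\ge r/C_1,$$
where $C_1$ is chosen in the next lemma.

**Lemma 2.** *There is a constant $C_1$ such that for every $\omega$ and $0<r\le1$ there is a level $n$ with the following property. For all $\omega'$ near $\omega$, the set $\mathbb C\setminus K_n(\omega')$ is tiled by squares $Q$ such that:*

*(a) the side of $Q$ is comparable to its distance from $K_n(\omega')$;*

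*(b) the squares $2Q$ miss $K_n(\omega')$, and no point lies in more than $C_1$ of them;*

*(c) if $Q$ is within distance $r$ of $K_n(\omega')$, then $f_{\omega'}^k\circ\alpha_Q\in\mathcal U(r)$ for some $k\ge0$.*

*Proof.* Choose $n$ with $r_n(\omega)\asymp r$, and take a Whitney tiling with a sufficiently small constant. Then (a) and (b) hold.

For a polynomial, the dynamics off $J$ is $w\mapsto w^2$ in the Böttcher coordinate. By the Koebe theorem, a disk around $z$ of radius $c\operatorname{dist}(z,J)$ is mapped by some iterate univalently onto a domain of definite size, staying in a prescribed neighborhood of $J$ on the way. By (P2) and quasisymmetry the same holds for $g_n$ near $K_n$, with sizes measured by $r_n$. For the remaining squares in (c) take $k=0$. ∎

We next describe the perturbations.

**Definition 1.** *Let $\omega$ be eventually $A$. A thinning of $\omega$ is a sequence $\omega^m\to\omega$ of eventually $A$ sequences such that, for every $n$, the indicator functions of $K_n^m=K_n(\omega^m)$ converge weakly.*

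Every sequence of eventually $A$ sequences converging to $\omega$ contains a thinning. The weak limit is supported on $K_n$ and is $g_n$-invariant. By Lemma 1 it equals $\theta_n1_{K_n}$ for a constant $\theta_n\in[0,1]$. We call $d=1-\theta_0$ the *loss*. Thus $|J(\omega^m)|\to(1-d)|J(\omega)|$. A superscript $m$ always refers to $\omega^m$.

**Lemma 3.** *For every thinning and every $n$ there is a number $\beta\asymp\beta_n(\omega)$ such that*
$$d\,\theta_n=(1-d)(1-\theta_n)\,\beta .$$

*Proof.* Use the same range $V_n$ for $g=g_n$ and for $g^m=g_n^m$. Put $W_k=g^{-k}(V_n)$ and $W_k^m=(g^m)^{-k}(V_n)$. On $\mathcal A_n^m$ define
$$p(z)=\sum_{i\ge k}\ \sum_{(g^m)^i(\zeta)=z}\big|((g^m)^i)'(\zeta)\big|^{-2}.$$
The preimages of $\mathcal A_n^m$ of order at least $k$ tile $W_k^m\setminus K_n^m$. So the integral of $p$ over $\mathcal A_n^m$ is $|W_k^m\setminus K_n^m|$, and its integral over $\mathcal A_n^m\setminus J^m$ is $|W_k^m\setminus J^m|$.

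All inverse branches extend to disks of radius $cr_n$. By the Koebe theorem, the normalized densities $p/\int p$ are equicontinuous and comparable to $r_n^{-2}$. Let $q$ be a limit of them as $m\to\infty$. Then
$$|W_k|-(1-d)|W_k\cap J|=\big(|W_k|-\theta_n|K_n|\big)\Big(d+(1-d)\int_{\mathcal A_n\setminus J}q\Big),$$
and the last integral is comparable to $\beta_n$. Let $k\to\infty$ along a subsequence. Since $W_k$ decreases to $K_n$, we obtain $d=(1-\theta_n)(d+(1-d)\beta)$. ∎

The purpose of the next three lemmas is to produce a thinning with a prescribed loss, up to a bounded factor.

**Lemma 4.** *Suppose $\omega$ is eventually $A$ and $n<N$. Let $Z$ be the set of points of $U_n$ whose $g_n$-orbit meets $V_N$. Let $Y$ be the set of points of $\mathcal A_N$ whose $g_n$-orbit never returns to $V_N$. Then*
$$|Z|\le|K_n|\,\big(1+C|Y|/|K_N|\big).$$

*Proof.* On $\mathcal A_N$ put
$$p(z)=\sum_{i\ge0}\ \sum_{g_n^i(\zeta)=z}|(g_n^i)'(\zeta)|^{-2}.$$
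For $E\subset\mathcal A_N$, the number $\int_Ep$ is the integral, over initial points, of the number of visits to $E$. The Koebe theorem gives $\sup p\le C\inf p$.

The orbit of a point of $Z\setminus K_n$ has a last visit to $V_N$, and this visit is in $Y$. Hence
$$|Z|\le|K_n|+\int_Yp\le |K_n|+C|Y|\inf p.$$

Let $X=\mathcal A_N\cap g_{N-1}^{-L}(K_N)$. An orbit which visits $X$ lies in $K_n$. It visits $X$ at most $L$ times, since $X\subset K_{N-1}$ and the orbit of $K_N$ misses $\mathcal A_N$. By (1),
$$L|K_n|\ge\int_Xp\ge c|K_N|\inf p .$$
Combining the two inequalities proves the lemma. ∎

**Lemma 5.** *Let $w$ be a finite word and let $\tau$ be eventually $A$. Then $|J(wA^m\tau)|\to|J(wA^\infty)|$ as $m\to\infty$.*

*Proof.* We first find integers $k\le M$ and a constant $c_0>0$ such that, for every eventually $A$ sequence,
$$x_n\ge\min(c_0,\,2x_{n+k})\qquad\text{whenever } T^n\omega \text{ begins with } A^M. \tag{3}$$

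Consider the polynomial with combinatorics $A^\infty$. Fix a large constant $C'$ and a small neighborhood of its Julia set. Let $G$ be the open set of points whose orbits enter $B(0,r_k/C')$ at a positive time, without leaving that neighborhood before. By Lemma 1, $G$ contains almost every point of the Julia set. So $|G|\ge c$, and the density of $G$ in $B(0,C'r_k)$ is as close to one as we like when $k$ is large.

Compact subsets of $G$ keep their defining property for nearby polynomials. Transfer these two estimates to $g_n$ by (P2), quasisymmetry and (P4). We get a constant $c>0$ such that, for every $\varepsilon>0$, there are $k$ and $M$ for which the sets of Lemma 4, with $N=n+k$, satisfy
$$|Z|\ge cr_n^2,\qquad |Y|\le\varepsilon r_N^2$$
whenever $T^n\omega$ begins with $A^M$. Lemma 4 gives $x_n\ge c/(1+C\varepsilon/x_{n+k})$. This implies (3) if $\varepsilon$ is small.

Now put $\omega^m=wA^m\tau$ and fix $n\ge|w|$. Iterate (3) until reaching a level $n'$ at which $T^{n'}\omega^m=A^i\tau$ with $i<M$. By (P2) and (P4), $x_{n'}$ has a positive lower bound independent of $m$. The number of iterations tends to infinity with $m$. Hence $x_n(\omega^m)\ge c_0$ for large $m$.

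So every thinning contained in $(\omega^m)$ has $\theta_n\ge c$ for all $n\ge|w|$. By Lemma 3 its loss is at most $C\beta_n(wA^\infty)$, which tends to zero as $n\to\infty$. The loss is therefore zero. ∎

**Lemma 6.** *There is a constant $C_2$ such that every eventually $A$ sequence has, for every $0<\delta\le1/2$, a thinning with loss in $[\delta/C_2,\delta]$.*

*Proof.* Write $\omega=wA^\infty$, and put
$$\omega(m,b)=wA^mB^bA^\infty,\qquad \ell(m,b)=1-|J(\omega(m,b))|/|J(\omega)|.$$
For fixed $m$, upper semicontinuity of area gives $\ell(m,b)\to1$ as $b\to\infty$. For fixed $b$, Lemma 5 gives $\ell(m,b)\to0$ as $m\to\infty$. So there are pairs $(m,b)$, with $m$ arbitrarily large, such that
$$\ell(m,b)>\delta\ge\ell(m+1,b).$$
Along a subsequence, $\omega(m,b)$ and $\omega(m+1,b)$ form two thinnings of $\omega$. Denote their data by $d,\theta_n$ and $d',\theta'_n$. Then $d\ge\delta\ge d'$, and we must bound $d'$ from below.

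Lemma 3 gives $\theta_N\le C\beta_N/\delta$ for every $N$. We also have
$$T^{|w|}\omega(m,b)=T^{|w|+1}\omega(m+1,b).$$
So for $N\ge|w|$, (P2) and (P4) give
$$\theta'_{N+1}\le C\,\theta_N^{1/M_N},\qquad M_N=1+Ce^{-c(N-|w|)} .$$
Here we used $x_N(\omega)\asymp x_{N+1}(\omega)\asymp1$.

By (2), $\log(1/\beta_N)$ grows at most linearly in $N$. Hence $\beta_N^{1/M_N}/\beta_N\to1$. For large $N$ we obtain
$$\theta'_{N+1}\le C\beta_N/\delta\le 1/2 ,$$
since $\beta_N\to0$. Apply Lemma 3 to the second thinning at level $N+1$. With (2) it gives
$$d'\,\theta'_{N+1}\ge c\beta_{N+1}\ge c\beta_N .$$
Thus $d'\ge\delta/C_2$. ∎

We now turn to conductivities. These are measurable functions, or symmetric matrix fields, bounded above and bounded away from zero. We use three standard facts. For the first two see [MT] or [Al, Chapters 1–2]; for the third see [AIM, Chapter 16].

**(H1) Homogenization.** A sequence $a^m$ with uniform bounds has an $H$-convergent subsequence, with limit a symmetric matrix field $a$. The limit is local, monotone and homogeneous in $a^m$. It is compatible with converging conformal changes of variable. Minima of Dirichlet problems converge. If $v^m\to v$ weakly in $H^1(O)$, then
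$$\int_O a\nabla v\cdot\nabla v\le\liminf\int_Oa^m|\nabla v^m|^2 .$$
If the $v^m$ solve $\operatorname{div}(a^m\nabla v^m)=0$, then their fluxes converge weakly to that of $v$, and their energy densities converge weakly as measures.

**(H2) The Hashin–Shtrikman bound** [HS]. Suppose $a^m$ takes two values $t<\tau$, and the indicator of $\{a^m=t\}$ converges weakly to $\theta$. At almost every point where the $H$-limit is a scalar, that scalar is at most
$$H(\tau,t,\theta)=\tau\,\frac{1-\theta\nu}{1+\theta\nu},\qquad \nu=\frac{\tau-t}{\tau+t}.$$

**(H3) Principal solutions.** If $a$ is scalar and equals $1$ near infinity, there is a unique quasiconformal map $h(z)=z+O(1/z)$ with
$$\bar\partial h=\frac{1-a}{1+a}\,\overline{\partial h}.$$
Its real part solves $\operatorname{div}(a\nabla v)=0$. If scalar conductivities, uniformly bounded and equal to $1$ off a fixed disk, $H$-converge to a scalar one, then these maps converge uniformly. (This follows from compactness, (H1) and uniqueness.)

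For $0<\sigma\le1$ let $a_{\omega,\sigma}$ equal $\sigma$ on $J(\omega)$ and $1$ elsewhere. Let $h_{\omega,\sigma}$ be its principal solution. It is conformal off $J(\omega)$.

We shall use the following observation twice. Along a thinning, consider conductivities equal to one constant on $K_n^m$ and to another constant elsewhere. They are $g_n^m$-invariant, so any $H$-limit is $g_n$-invariant, the matrices being conjugated by the rotation part of $g_n'$. Its eigenvalues are constant on $K_n$ by Lemma 1. They are equal, since otherwise an eigendirection would be an invariant line field. Thus

$$\text{the } H\text{-limit is a constant scalar on } K_n. \tag{4}$$

For a harmonic function $u$ on $\operatorname{int}2Q_0$ and $\varphi\in\mathcal U(r)$, put
$$D_i(u)=\int_{iQ_0}|\nabla u|^2\quad(i=1,2),\qquad 
E(a,\varphi,u)=\min_{v-u\in H^1_0(Q_0)}\int_{Q_0}(a\circ\varphi)|\nabla v|^2 .$$
Both $\mathcal U(r)$ and the set of $u$ with $D_2(u)\le1$, modulo constants, are compact for locally uniform convergence. So $H$-convergence implies convergence of $E$, uniformly over these sets. Similarly, along a thinning with loss $d$,
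$$|Q_0\cap\varphi^{-1}(J^m)|\to(1-d)\,|Q_0\cap\varphi^{-1}(J)|\quad\text{uniformly on }\mathcal U(r). \tag{5}$$

**Definition 2.** *The pair $(\omega,\sigma)$ has property $(s,d)$ if there is $0<r\le1$ such that, for all $\varphi\in\mathcal U(r)$ and all harmonic $u$,*

*(a) $|Q_0\setminus\varphi^{-1}(J)|\ge(1-s^2)d$, and*

*(b) $E(a_{\omega,\sigma},\varphi,u)\le\sigma e^s\big(D_1(u)+s^3D_2(u)\big)$.*

In words: at scale $r$ the holes take up a fraction about $d$ of the area, yet they raise the conductivity by a factor of at most about $e^s$. The main point is that this property can be passed on.

**Lemma 7.** *There are constants $s_0>0$ and $C_3$ with the following property. Suppose that $\omega$ is eventually $A$, that $0<\sigma<1$, and that $(\omega,\sigma)$ has property $(s,d)$ with $0<s\le s_0$. Let $(\omega^m)$ be a thinning with loss $d'\le1/4$, where $1/(2C_2)\le d'/d\le C_2$. Define $s'$ by*
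$$\frac{s'}{d'}=\frac sd\cdot\frac{1+C_3s^2}{1-d'} .$$
*Then there is $0<\sigma'\le\sigma$ such that, along a subsequence, $h_{\omega^m,\sigma'}\to h_{\omega,\sigma}$ uniformly and $(\omega^m,\sigma')$ has property $(s',d')$ for large $m$.*

*Proof.* By (H1) and (4), we may assume that for every $0<t\le1$ the sequence $a_{\omega^m,t}$ $H$-converges to $a_{\omega,\Phi(t)}$ for some number $\Phi(t)$. To see this, diagonalize over rational $t$ and note that $\log\Phi$ is $1$-Lipschitz in $\log t$. We have $\Phi(t)\ge t$ and $\Phi(1)=1$.

Let $r$ be the scale in Definition 2 and let $n$ be given by Lemma 2. Write $K=K_n$ and $K^m=K_n^m$. Let $O$ and $O'$ be the $\varepsilon$- and $C\varepsilon$-neighborhoods of $K$, where $\varepsilon$ is small. Call a square of the tiling of $\mathbb C\setminus K^m$ *near* if it meets $O$. For large $m$, every near square satisfies Lemma 2(c) and has $2Q\subset O'$. Put
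$$\kappa=\frac{d'}{(1-d')d},\qquad\text{so that}\qquad \frac1{2C_2}\le\kappa\le2C_2 .$$

*Step 1: area.* The set $J^m$ is completely invariant. By Lemma 2(c), Definition 2(a) and (5), the density of $\mathbb C\setminus J^m$ in every near square is at least
$$d'+(1-d')(1-s^2)d-o(1).$$
Sum over the near squares, let $m\to\infty$, and then let $\varepsilon\to0$. After division by $|K|$ we obtain
$$d'\ge(1-\theta_n)\big(d'+(1-d')(1-s^2)d\big).$$
Hence $1/\theta_n\le1+\kappa/(1-s^2)$, and so
$$\theta_n\ge\frac{1-s^2}{1+\kappa}. \tag{6}$$

*Step 2: a trial conductivity.* Put $\tilde s=s+2C_1s^3$ and $x=(1+\kappa)s+Cs^3$. If $C$ is large and $s_0$ is small, then (6) and the inequalities $y-y^3/3\le\tanh y\le y$ give
$$\theta_n\tanh(x/2)>\tanh(\tilde s/2).$$
Put $t=\sigma e^{\tilde s-x}<\sigma$. The last inequality says exactly that
$$H(\sigma e^{\tilde s},t,\theta_n)<\sigma . \tag{7}$$
Also $\log(\sigma/t)\le\kappa s+Cs^3\le s'$ for a suitable constant $C_3$.

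*Step 3: we have $\Phi(t)\le\sigma$.* Suppose instead that $\Phi(t)=\lambda\sigma$ with $\lambda>1$. Write $a^m=a_{\omega^m,t}$. Its $H$-limit is at most $\lambda a_{\omega,\sigma}$. So for large $m$, Definition 2(b) gives
$$E(a^m,\varphi,u)\le\lambda\sigma e^s\big(D_1(u)+2s^3D_2(u)\big)\quad\text{for all }\varphi\in\mathcal U(r)\text{ and all }u. \tag{8}$$

Put $\tau=\lambda\sigma e^{\tilde s}$. Let $b^m$ equal $t$ on $K^m$ and $\tau$ elsewhere. Along a subsequence, $b^m$ $H$-converges to a conductivity $b$, equal to $\tau$ off $K$ and, by (4), to a constant $b_0$ on $K$. The function $H$ is homogeneous in $(\tau,t)$ and increasing in $t$. So (H2) and (7) give
$$b_0\le H(\tau,t,\theta_n)\le\lambda H(\sigma e^{\tilde s},t,\theta_n)<\lambda\sigma . \tag{9}$$

Let $u^m$ and $u$ be the real parts of the principal solutions for $b^m/\tau$ and $b/\tau$. Then $u^m$ is harmonic off $K^m$, $u^m\to u$, and $\nabla u\ne0$ almost everywhere.

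On each near square replace $u^m$ by the function of least $a^m$-energy with the same boundary values. Call the result $v^m$. Since $a^m\circ f_{\omega^m}=a^m$, Lemma 2(c) and (8) give
$$\int_Qa^m|\nabla v^m|^2\le\lambda\sigma e^s\Big(\int_Q|\nabla u^m|^2+2s^3\int_{2Q}|\nabla u^m|^2\Big).$$
On $K^m$ we have $v^m=u^m$ and $a^m=b^m$. Summing, and using Lemma 2(b), we get
$$\int_Oa^m|\nabla v^m|^2\le\int_{O'}b^m|\nabla u^m|^2. \tag{10}$$

Let $v$ be a weak limit of $v^m$ in $H^1(O)$. Then $v=u$ almost everywhere on $K$. Indeed, fix $\eta>0$. The squares of side at least $\eta$ miss $K$ when $m$ is large. On the union of the other squares, the Poincaré inequality shows that $\|v^m-u^m\|_2=O(\eta)$.

It follows that $\nabla v=\nabla u$ almost everywhere on $K$. Now (H1) and (10) give
$$\lambda\sigma\int_K|\nabla u|^2\le\int_{O'}b\,|\nabla u|^2 .$$
As $\varepsilon\to0$, the right side tends to $b_0\int_K|\nabla u|^2$. Thus $\lambda\sigma\le b_0$, which contradicts (9).

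*Step 4: the new pair.* By continuity there is $\sigma'\in[t,1)$ with $\Phi(\sigma')=\sigma$. Then
$$\sigma'\le\sigma\le\sigma'e^{s'}.$$
The conductivities $a_{\omega^m,\sigma'}$ $H$-converge to $a_{\omega,\sigma}$, so the principal solutions converge by (H3).

By Lemma 1 and the Koebe theorem, $|Q_0\setminus\varphi^{-1}(J(\omega))|\to0$ uniformly on $\mathcal U(r')$ as $r'\to0$. Use $u$ itself as a competitor in the definition of $E$, and note that $\sup_{Q_0}|\nabla u|^2\le CD_2(u)$. For a small enough $r'$ we obtain
$$E(a_{\omega,\sigma},\varphi,u)\le\sigma\big(D_1(u)+\tfrac12s'^3D_2(u)\big),\qquad\varphi\in\mathcal U(r').$$
Fix this $r'$. For large $m$, the pair $(\omega^m,\sigma')$ then satisfies (b) with $s'$ in place of $s$. It satisfies (a) with $s'$ and $d'$ by (5). ∎

*Proof of Theorem 1.* Fix a finite word $w$. We construct pairs $(\omega_j,\sigma_j)$ with property $(s_j,d_j)$, where $\omega_j$ begins with $w$ and is eventually $A$, and
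$$\frac1{4C_2j}\le d_j\le\frac1{4j}.$$

To start, use Lemma 6 to choose a thinning of $wA^\infty$ with such a loss $d_1$. Choose a small $s_1>0$, to be specified below, and put $\sigma_1=e^{-s_1}$. Let $\omega_1$ be a late term of the thinning. Condition (a) holds with $r=1$ by (5). Condition (b) holds because $a_{\omega_1,\sigma_1}\le1$.

Suppose $(\omega_j,\sigma_j)$ has been constructed and $s_j\le s_0$. Choose a thinning of $\omega_j$ with loss $d_{j+1}$ in the required range. Apply Lemma 7, and let $\omega_{j+1}$ be a late term. Then
$$\frac{s_{j+1}}{d_{j+1}}=\frac{s_j}{d_j}\cdot\frac{1+C_3s_j^2}{1-d_{j+1}} .$$
We have $\prod_{i=2}^j(1-d_i)^{-1}\le j^{1/3}$. So, as long as $\prod_{i<j}(1+C_3s_i^2)\le2$,
$$s_j\le2C_2\,s_1\,j^{-2/3}.$$
These bounds are square summable. If $s_1$ is small enough, induction shows that the product always stays below $2$ and that $s_j\le s_0$ for all $j$. The construction therefore continues forever.

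Write $h_j=h_{\omega_j,\sigma_j}$. At each step $\omega_{j+1}$ can be taken as close to $\omega_j$ as we please, and $h_{j+1}$ as uniformly close to $h_j$ as we please. We make the choices so that the following hold.

1. $|J(\omega_{j+1})|\le(1-d_{j+1}/2)\,|J(\omega_j)|$.
2. The $\omega_j$ converge to a sequence $\omega$ beginning with $w$, and $|J(\omega)|\le|J(\omega_j)|+1/j$ for every $j$. This is possible by upper semicontinuity of area.
3. The $h_j$ converge uniformly to a map $h$, and for every $j$,
$$\|h-h_j\|_\infty<\tfrac13\inf\{|h_j(z)-h_j(z')|:\ |z-z'|\ge1/j\}.$$
4. $\|h-h_1\|_\infty<\|h_1-\mathrm{id}\|_\infty$. The right side is positive because $\sigma_1<1$ and $|J(\omega_1)|>0$.

Since $\sum d_j=\infty$, conditions 1 and 2 give $|J(\omega)|=0$. By condition 3, $h$ is injective, so it is a homeomorphism of the sphere.

Every compact subset of $\mathbb C\setminus J(\omega)$ misses $J(\omega_j)$ for large $j$. Hence $h$ is conformal off $J(\omega)$, and $h(z)=z+O(1/z)$. By condition 4 it is not the identity, so it is not a Möbius transformation.

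Thus $J(\omega)$ has zero area and is not conformally removable. The word $w$ was arbitrary, so such sequences are dense in $\Sigma$. This proves Theorem 1. ∎

## References

[A] K. Astala, Area distortion of quasiconformal mappings, *Acta Math.* 173 (1994).

[AIM] K. Astala, T. Iwaniec and G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[Al] G. Allaire, *Shape Optimization by the Homogenization Method*, Springer, 2002.

[AL1] A. Avila and M. Lyubich, Examples of Feigenbaum Julia sets with small Hausdorff dimension, in *Dynamics on the Riemann Sphere*, EMS, 2006.

[AL2] A. Avila and M. Lyubich, Hausdorff dimension and conformal measures of Feigenbaum Julia sets, *J. Amer. Math. Soc.* 21 (2008).

[AL3] A. Avila and M. Lyubich, The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes, *Publ. Math. IHÉS* 114 (2011).

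[AL4] A. Avila and M. Lyubich, Lebesgue measure of Feigenbaum Julia sets, *Ann. of Math.* 195 (2022).

[B] C. Bishop, Some homeomorphisms of the sphere conformal off a curve, *Ann. Acad. Sci. Fenn.* 19 (1994).

[BC] X. Buff and A. Chéritat, Quadratic Julia sets with positive area, *Ann. of Math.* 176 (2012).

[DS] A. Dudko and S. Sutherland, On the Lebesgue measure of the Feigenbaum Julia set, *Invent. Math.* 221 (2020).

[GS] J. Graczyk and S. Smirnov, Non-uniform hyperbolicity in complex dynamics, *Invent. Math.* 175 (2009).

[HS] Z. Hashin and S. Shtrikman, A variational approach to the theory of the effective magnetic permeability of multiphase materials, *J. Appl. Phys.* 33 (1962).

[J1] Y. Jiang, On the quasisymmetrical classification of infinitely renormalizable maps, I. Maps with Feigenbaum's topology, Stony Brook IMS Preprint 1991/19a.

[J2] Y. Jiang, Infinitely renormalizable quadratic polynomials, *Trans. Amer. Math. Soc.* 352 (2000).

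[Jo] P. Jones, On removable sets for Sobolev spaces in the plane, in *Essays on Fourier Analysis in Honor of Elias M. Stein*, Princeton, 1995.

[K1] J. Kahn, Holomorphic removability of Julia sets, arXiv:math/9812164.

[K2] J. Kahn, A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics, Stony Brook IMS preprint, 2006.

[L] M. Lyubich, Dynamics of quadratic polynomials, I–II, *Acta Math.* 178 (1997).

[LMMN] M. Lyubich, S. Merenkov, S. Mukherjee and D. Ntalampekos, David extension of circle homeomorphisms, welding, mating, and removability, arXiv:2010.11256.

[M1] C. McMullen, *Complex Dynamics and Renormalization*, Princeton, 1994.

[M2] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton, 1996.

[MT] F. Murat and L. Tartar, *H*-convergence, and Calculus of variations and homogenization, in *Topics in the Mathematical Modelling of Composite Materials*, Birkhäuser, 1997.

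[N] D. Ntalampekos, CNED sets and Sobolev removability, arXiv:2612.05424.

[Y] M. Younsi, On removable sets for holomorphic functions, *EMS Surv. Math. Sci.* 2 (2015).
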